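\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\gap}{\vspace{2ex}}
\begin{document}

\title[Two-jet determination in arbitrary codimension]{Two-Jet Determination for Weakly Pseudoconvex CR Manifolds of Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that local automorphisms of a weakly pseudoconvex generic submanifold of $\C^N$, of any codimension, are determined by their 2-jets at every point where the manifold has finite type both in the sense of Bloom--Graham and in the sense of D'Angelo. The Levi form may vanish at the point. The order two is optimal, and neither finite type condition can be dropped.
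\end{abstract}

\textbf{1. Introduction}

\gap

By the work of Cartan, Tanaka, and Chern and Moser \cite{CM}, an automorphism of a Levi-nondegenerate real-analytic hypersurface is determined by its 2-jet at a point. Determination by \emph{some} finite jet is now known in great generality (see \cite{LM07} and the survey \cite{LM22}), but the order depends on the manifold. It can be arbitrarily large for Levi-degenerate hypersurfaces in $\C^3$ \cite{KM}, and also for Levi-nondegenerate quadrics of higher codimension \cite{GM}. It is natural to ask whether pseudoconvexity restores the order two. The terms used below are defined in Section 2.

\gap

\textbf{The 2-jet determination problem.} Let $M\subset\C^N$ be a pseudoconvex generic submanifold of codimension $d$, of finite Bloom--Graham type and finite D'Angelo type at $p$. Is every local automorphism of $M$ determined by its 2-jet at $p$?

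\gap

For $d=1$ and $N=2$ the answer is positive, even without pseudoconvexity (Ebenfelt, Lamel and Zaitsev \cite{ELZ}). For $d=1$ and $N\geq3$, Kim and Kol\'a\v{r} \cite{KK} obtained a positive answer for a class of weakly pseudoconvex hypersurfaces of finite multitype, using the model theory of \cite{KMZ}. For $d\geq2$, Tumanov \cite{T20} settled the case in which $M$ is strongly pseudoconvex and Levi generating. The recent theorem of Bertrand and Meylan \cite{BM} unifies his result with the other 2-jet theorems proved by stationary discs, and it too requires a nondegenerate Levi form at $p$. Generalized stationary discs for some degenerate manifolds are studied in \cite{AM}. To our knowledge, no bound independent of $M$ was available for weakly pseudoconvex manifolds of codimension $d\geq2$.

In this paper we solve the problem affirmatively for all $N$ and $d$ (Theorem 14). Pseudoconvexity means here that the values of the Levi form lie in a proper convex cone. This covers strongly pseudoconvex manifolds and the generic edges of piecewise smooth pseudoconvex domains. The theorem concerns formal maps. For real-analytic manifolds it therefore gives equality of holomorphic maps, while for smooth manifolds it gives equality of Taylor series.

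There are two difficulties. First, the usual polynomial models of $M$ may be holomorphically degenerate, so that their symmetries carry no useful information. Second, in higher codimension the model equations depend on $\re w$, and the translations that underlie the hypersurface theory are missing. We deal with them as follows.

1) We replace weights of coordinates by a divisorial valuation. An extremal valuation gives a holomorphically nondegenerate model. This is where finite D'Angelo type is used.

2) We choose the weights of the transversal variables so that the model is minimal.

3) A nontrivial automorphism with trivial 2-jet gives a nonzero homogeneous vector field $X_0$ tangent to the model. We prove that its flow is rational on a distinguished space of functions.

4) We compose a plurisubharmonic defining function of the model with this flow. The composition has no essential poles: such poles would have to avoid a wedge, and this contradicts Hopf's lemma.

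5) We move each point of an attached disc along the flow, for a time that is real on the boundary and has a simple pole at one point. The maximum principle and Liouville's theorem then give $X_0=0$.

Several of these steps have predecessors. Lexicographically extremal weights go back to Catlin \cite{Ca}. Step 2 is a version of the construction of Bloom and Graham \cite{BG}; see also Beloshapka \cite{Be}. Rationality arguments with Segre varieties are due to Webster \cite{We} and Tumanov \cite{T88b}, and \cite{Be} proves birationality for homogeneous models. The use of Hopf's lemma against a map with high boundary contact comes from Burns and Krantz \cite{BK}.

\gap

\textbf{2. Finite Type and Pseudoconvexity}

\gap

Let $M\subset\C^N$ be a $C^\infty$ generic submanifold of codimension $d\geq1$ and CR dimension $n=N-d\geq1$. Near $p=0$ it is given by $\rho=(\rho_1,\dots,\rho_d)=0$, where the $\rho_j$ are real and $\partial\rho_1\wedge\dots\wedge\partial\rho_d\neq0$.

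\gap

\textbf{Definition 1.} $M$ has \textit{finite Bloom--Graham type} at $p$ if the CR vector fields, their conjugates and their iterated brackets span $\C T_pM$. For real-analytic $M$ this is equivalent to minimality, and we then also say that $M$ is \textit{minimal} at $p$.

\gap

\textbf{Definition 2.} $M$ has \textit{finite D'Angelo type} at $p$ if there is an integer $T$ such that $\ord(\rho\circ\gamma)\leq T\ord\gamma$ for every nonconstant holomorphic germ $\gamma:(\C,0)\to(\C^N,p)$.

\gap

By truncation, the same inequality then holds for formal curves.

\gap

\textbf{Definition 3.} $M$ is \textit{pseudoconvex} near $p$ if $\rho$ can be chosen so that each form $\partial\bar\partial\rho_j$ is nonnegative on $T^{1,0}_qM$ for all $q\in M$ near $p$.

\gap

For $d=1$ this is the usual notion. A generic intersection of $d$ pseudoconvex hypersurfaces is pseudoconvex. So is a strongly pseudoconvex manifold: if the Levi form of $\rho_1$ is positive definite, take $\rho_1$ and $\rho_1+\varepsilon\rho_j$, $j\geq2$.

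A \textit{formal automorphism} of $(M,0)$ is an invertible formal map $H:(\C^N,0)\to(\C^N,0)$ such that $(H,\bar H)$ preserves the ideal generated by the complexified Taylor series of $\rho$. We use formal \textit{normal coordinates} $(z,w)\in\C^n\times\C^d$ (see \cite[Ch. IV]{BER}). In them $M$ and its complexification are given by
$$\im w=\Phi(z,\bar z,\re w)\qquad\text{and}\qquad w=Q(z,\chi,\tau),$$
where $(\chi,\tau)$ stands for $(\bar z,\bar w)$ and
$$\Phi(z,0,u)=\Phi(0,\chi,u)=0,\qquad Q(z,0,\tau)=Q(0,\chi,\tau)=\tau .$$
An invertible change $w\mapsto G(w)$ with real coefficients preserves normality. Put
$$P(z,\chi)=\Phi(z,\chi,0).$$
For curves in $\{w=0\}$, Definition 2 gives
\begin{equation}\label{type}
\ord P(\gamma,\bar\gamma)\leq T\ord\gamma .
\end{equation}

We shall use two known theorems.

\gap

\textbf{Theorem 4} (Tumanov \cite{T88a}; see also \cite[Ch. VIII]{BER}). \textit{Let a real-analytic generic manifold $S=\{\rho=0\}$ be minimal at $q$.}

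1) \textit{For each neighborhood $B$ of $q$ in $S$ there are a neighborhood $U$ of $q$ and a nonempty open convex cone $\Gamma\subset\R^d$ such that all continuous CR functions on $B$ extend holomorphically to the wedge $\{Z\in U:\rho(Z)\in\Gamma\}$.}

2) \textit{The boundaries of the analytic discs $A$ of class $C^{1,\alpha}$ attached to $S$ with $A(1)=q$ cover a nonempty open subset of $S$.}

\gap

\textbf{Theorem 5} (Baouendi, Ebenfelt and Rothschild \cite{BER96}). \textit{Let $S$ be a connected real algebraic generic manifold that is holomorphically nondegenerate and minimal at some point. Every local biholomorphism sending an open piece of $S$ into a real algebraic manifold of the same dimension is algebraic.}

\gap

Holomorphic nondegeneracy means that no nonzero germ of a holomorphic vector field of type $(1,0)$ is tangent to $S$.

\gap

\textbf{3. The Model Surface}

\gap

From now on $M$ satisfies Definitions 1--3.

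Let $\ord_E$ be a divisorial valuation of $\C(z)$ centered at the origin. Thus $\pi:\tilde Z\to\C^n$ is a birational morphism from a smooth variety, and $E$ is a prime divisor with $\pi(E)=\{0\}$. After shrinking $\tilde Z$ we may assume that it is affine, that $E=\{x=0\}$ where $x$ belongs to a system of \'etale coordinates, and that the Jacobian of $\pi$ is $x^{c-1}$ times a unit.

Taylor expansion in $x$ turns each $h\in\C[[z]]$ into a series $\sum h_kx^k$ with $h_k\in\mathcal O(E)$. The operators $\partial/\partial z_i$ extend to Laurent series in $x$ and lower the order by at most $c$. In particular a nonzero $h$ has a nonzero expansion. Its first term, the \textit{initial form} of $h$, is a regular function on
$$Y=\C\times E .$$
We write $y=(x,e)$ for points of $Y$ and $\eta$ for points of the conjugate variety $\bar Y$. Series in $(z,\chi)$ are expanded in the same way. The variable $x$ and its conjugate have weight one, and functions on $E$ and $\bar E$ have weight zero.

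Let $m$ be the least weight occurring in the vector $P$, and let $P^0(y,\eta)$ be the component of $P$ of weight $m$. It is Hermitian symmetric. The \textit{essential space} is the smallest subspace $\mathcal E\subset\mathcal O(Y)$ such that $P^0\in(\mathcal E\otimes\bar{\mathcal E})^d$. It is finite-dimensional and is spanned by initial forms of polynomials vanishing at the origin.

\gap

\textbf{Lemma 6.} \textit{The valuation can be chosen so that $\mathcal E$ contains $n$ algebraically independent functions.}

\textbf{Proof.} Let $V$ be the space of polynomials in $z$ of degree at most $T$ that vanish at $0$. Let $\tilde P\in(V\otimes\bar V)^d$ be the truncation of $P$. It also satisfies \eqref{type}. For a basis $h=(h_1,\dots,h_r)$ of $V$ write
$$\tilde P=\sum p_{ij}\,h_i(z)\bar h_j(\chi),\qquad p_{ij}\in\C^d .$$
Let $I_h\subset\C[\xi_1,\dots,\xi_r]$ be the ideal of relations among the $h_i$. For a weight vector $a\in\R^r$ and an ideal $I$, let $\ini_aI$ be the ideal generated by the components of lowest weight of the elements of $I$. Denote by $\mathcal S$ the set of $a\in\R^r_{>0}$ for which some basis $h$ has the following two properties:

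(A) $a_i+a_j\geq1$ whenever $p_{ij}\neq0$;

(B) $\ini_aI_h$ lies in a prime ideal that contains no nonzero linear form.

The monomial basis with $a_i=\frac12\deg h_i$ shows that $\mathcal S$ is nonempty.

\gap

a) \textit{Rational points of $\mathcal S$ give valuations.} Let $a\in\mathcal S$ be rational, with common denominator $l$. The closure $\mathcal Y$ of the set
$$\{(t,\,t^{-la_1}h_1(z),\dots,t^{-la_r}h_r(z)):\ t\neq0,\ z\in\C^n\}$$
is irreducible of dimension $n+1$. Its fiber over $t=0$ is the zero set of $\ini_aI_h$. Hence $\ini_aI_h$ has a minimal prime $\mathfrak p$ of dimension $n$ without linear forms, and $\mathfrak p$ is $a$-homogeneous.

A prime divisor of the normalization of $\mathcal Y$ lying over $\mathfrak p$ defines a valuation of $\C(z,t)$. Normalize it so that $t^l$ has value one, and let $\nu$ be its restriction to $\C(z)$. If $f$ is $a$-homogeneous of weight $\alpha$, then $\nu(f(h))\geq\alpha$, with equality exactly when $f\notin\mathfrak p$. Thus $\nu(h_i)=a_i$, and the initial forms of the $h_i$ are linearly independent and generate an algebra isomorphic to $\C[\xi]/\mathfrak p$. The residue field of $\nu$ therefore has transcendence degree $n-1$. By Zariski's lemma \cite[Lemma 2.45]{KoMo}, $\nu$ is a multiple of some $\ord_E$.

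In the units of $\nu$, the curve $\gamma(\lambda)=\pi(\lambda,e)$ has order $\min a_i$ for generic $e$. By (A), $\tilde P(\gamma,\bar\gamma)$ has order at least one. So \eqref{type} gives
\begin{equation}\label{lower}
\min a_i\geq1/T .
\end{equation}

\gap

b) \textit{$\mathcal S$ is a finite union of closed rational polyhedra.} The homogenizations of the ideals $I_h$ differ by linear changes of variables. By Dub\'e's bound \cite{Du}, the degrees of their reduced Gr\"obner bases are bounded independently of $h$ and of the term order. Hence there is one finite arrangement of rational linear hyperplanes such that, for every $h$, the ideal $\ini_aI_h$ is constant on each cell. We also have
\begin{equation}\label{iter}
\ini_{a+\varepsilon b}I=\ini_b(\ini_aI)\qquad\text{for small }\varepsilon>0 .
\end{equation}
For these facts on initial ideals see \cite[\S\S2.4--2.6]{MS}.

Suppose that (B) holds for $(h,a)$ with the prime $\mathfrak p$, and let $a'$ lie in the closure of the cell of $a$. By \eqref{iter}, $\ini_aI_h=\ini_a(\ini_{a'}I_h)$. A product of powers of the minimal primes of $\ini_{a'}I_h$ lies in $\ini_{a'}I_h$. So one of these primes, $\mathfrak q$, satisfies $\ini_a\mathfrak q\subset\mathfrak p$. Then $\mathfrak q$ contains no linear form, and (B) holds for $(h,a')$.

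There are finitely many cells and finitely many sets $\{(i,j):p_{ij}\neq0\}$. Therefore $\mathcal S$ is a finite union of nonempty sets $\Pi\cap\R^r_{>0}$, where $\Pi$ is a closed rational polyhedron. Rational points are dense in each of them, so \eqref{lower} holds throughout. By convexity, $\Pi\subset\R^r_{>0}$.

The set $\mathcal S$ is invariant under permutations of the coordinates. It follows that $\mathcal S\cap\{a_1\leq\dots\leq a_r\}$ has a lexicographically least point, and this point is rational.

\gap

c) \textit{The least point gives the required valuation.} Let $a$ be this point, with $h$, $\mathfrak p$ and $\nu$ as in a). Let $\mathcal F$ be the fraction field of $\C[\xi]/\mathfrak p$. Denote by $V_\alpha\subset\mathcal F$ the span of the $\xi_i$ with $a_i=\alpha$. Put
$$P^*=\sum_{a_i+a_j=1}p_{ij}\,\xi_i\bar\xi_j,$$
and let $\mathcal E^*\subset\bigoplus V_\alpha$ be the smallest subspace with $P^*\in(\mathcal E^*\otimes\bar{\mathcal E}^*)^d$. It is graded.

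Suppose that $\mathcal F$ is not algebraic over $\C(\mathcal E^*)$. Take the least $\alpha$ such that some $g\in V_\alpha$ is transcendental over $\C(\mathcal E^*)$. Choose a discrete valuation $\mu$ of $\mathcal F$ that is trivial on $\C(\mathcal E^*)$ and has $\mu(g)<0$. Then $\mu=0$ on $V_\beta\setminus\{0\}$ for $\beta<\alpha$.

Change the basis $h$ within each group of equal weights so that the $\xi_i\in V_\beta$ include a basis of $\mathcal E^*\cap V_\beta$ and are adapted to $\mu$. The latter means that $\mu(\sum c_i\xi_i)=\min\{\mu(\xi_i):c_i\neq0\}$ on $V_\beta$. This is possible because two filtrations of a vector space split simultaneously. Put $b_i=\mu(\xi_i)$. We claim that $a+\varepsilon b\in\mathcal S$ for small $\varepsilon>0$.

If $p_{ij}\neq0$ and $a_i+a_j=1$, then $\xi_i,\xi_j\in\mathcal E^*$, so $b_i=b_j=0$. This gives (A). Next, the relations among the $\mu$-initial forms of the $\xi_i$ form a prime ideal containing $\ini_b(\ini_aI_h)$. Take a minimal prime of $\ini_b(\ini_aI_h)$ inside it. This prime is homogeneous for both $a$ and $b$. Since the basis is adapted, it contains no nonzero bihomogeneous linear form, and hence no nonzero linear form. By \eqref{iter} this gives (B).

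In $a+\varepsilon b$ the weights smaller than $\alpha$ are unchanged, and one of the weights equal to $\alpha$ has decreased. This contradicts the choice of $a$.

So $\mathcal E^*$ has transcendence degree $n$. In particular $P^*\neq0$. By \eqref{lower}, $P-\tilde P$ has weight greater than one. Hence $P^0=P^*$ and $\mathcal E=\mathcal E^*$. This proves Lemma 6.

\gap

We fix this valuation. A change $w\mapsto G(w)$ with real coefficients multiplies $P^0$ by $G'(0)$, so it does not affect $m$ or $\mathcal E$.

Now give $w_k$, $\tau_k$ and $u_k=\re w_k$ an integer weight $m_k\geq m$. Call the coordinates $w$ and the weights \textit{admissible} if each $\Phi_k$ has weight at least $m_k$. Equivalently, each $Q_k$ has weight at least $m_k$. The choice $m_1=\dots=m_d=m$ is admissible. For admissible data let $\Phi_k^0$ and $Q^0_k$ be the components of weight $m_k$. The \textit{model surface} and its complexification are
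$$M_0=\{\im w=\Phi^0(y,\bar y,\re w)\}\subset Y\times\C^d,\qquad \mathcal M_0=\{w=Q^0(y,\eta,\tau)\}.$$
Both are algebraic, and $M_0\cong Y\times\R^d$ is connected. They are invariant under the dilations
$$\delta_t(x,e,w)=(tx,\,e,\,t^{m_1}w_1,\dots,t^{m_d}w_d),$$
with $t$ real for $M_0$. On $\mathcal M_0$ we let the same complex $t$ act on both factors.

Let $\pi_1$ and $\pi_2$ be the projections of $\mathcal M_0$ to $(y,w)$ and to $(\eta,\tau)$. Their fibers form two foliations, and the leaves are copies of $\bar Y$ and of $Y$. Fix $e_0\in E$ and put $q_0=(0,e_0,0)$, $\eta_0=(0,\bar e_0)$. Normality gives
\begin{equation}\label{normal}
Q^0(y,\eta_0,\tau)=\tau .
\end{equation}

\gap

\textbf{Lemma 7.} \textit{There are admissible data for which $M_0$ is minimal at $q_0$.}

\textbf{Proof.} In the coordinates $(z,\chi,\tau)$, the CR fields of $M$ and their conjugates are
$$\frac{\partial}{\partial\chi_i}+\sum_k\frac{\partial\bar Q_k}{\partial\chi_i}(\chi,z,Q)\frac{\partial}{\partial\tau_k}\qquad\text{and}\qquad\frac{\partial}{\partial z_i}.$$
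For admissible data they lower weights by at most $c$. Their brackets of length at most $\ell$ span the tangent space at the origin, where $\ell$ depends only on $M$. So for each $k$ one of these brackets takes $\tau_k$ to a unit, and $m_k\leq\ell c$. We can therefore choose admissible data with maximal $\sum m_k$.

Let $\mathcal N$ be the local orbit of $(q_0,\bar q_0)$ under the two foliations of $\mathcal M_0$. By Nagano's theorem it is a germ of a complex submanifold. It has the form $\pi_1^{-1}(\mathcal N_1)=\pi_2^{-1}(\bar{\mathcal N}_1)$. By \eqref{normal}, $(y,w)\in\mathcal N_1$ if and only if $(\eta_0,w)\in\bar{\mathcal N}_1$. Hence $\mathcal N_1=Y\times O$, where $O\subset\C^d$ is a germ of a submanifold invariant under conjugation and dilations.

Such a germ is the graph of a real weighted homogeneous polynomial map. After a weight-preserving real change of $w$ we have $O=\{w_k=0,\ k\in J\}$ for some set $J$. For $k\in J$ the function $Q_k^0$ then lies in the ideal generated by the $\tau_j$, $j\in J$. Raising all the $m_k$ with $k\in J$ by one keeps the data admissible. By maximality $J$ is empty. This proves Lemma 7.

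\gap

We fix such data. Let $w'$ be the group of those $w_k$ for which $m_k=m$. For these $k$ we have $\Phi^0_k=P^0_k$, and for the others $P^0_k=0$. For $\theta\in\R^d$, let $\theta'$ be the corresponding part of $\theta$ and put
$$\varrho_\theta=\theta\cdot P^0(y,\bar y)-\im(\theta'\cdot w').$$
This function vanishes on $M_0$.

\gap

\textbf{Lemma 8.} 1) \textit{There is a basis $\theta^1,\dots,\theta^d$ of $\R^d$ such that each $\varrho_{\theta^j}$ is plurisubharmonic on $Y\times\C^d$.}

2) \textit{Let $L$ be a holomorphic vector field of type $(1,0)$. If each $L\varrho_{\theta^j}$ vanishes on a nonempty open subset of $M_0$, then the $Y$-component of $L$ is zero.}

3) \textit{$M_0$ is holomorphically nondegenerate.}

In 2) the domain of $L$ is assumed to be connected.

\textbf{Proof.} 1) Replace the formal coordinate change by a truncation of high order. Then $M$ is a smooth graph whose Taylor series agrees with $\Phi$ to high order. Write the functions of Definition 3 as $\rho_j=\sum_ka_{jk}(\Phi_k-\im w_k)$, and let $\theta^j$ be the rows of the invertible matrix $a(0)$.

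Near a point with $x\neq0$, pull $M$ back by the local biholomorphism $(x,e,w)\mapsto(\pi(tx,e),t^mw)$, and divide the equations by $t^m$. As $t\to0$ they converge in $C^2$ to $\im w=P^0(y,\bar y)$, while $a$ converges to $a(0)$. Nonnegativity of the Levi forms passes to the limit. So $\theta^j\cdot P^0$ is plurisubharmonic for $x\neq0$, and by continuity everywhere.

2) For $\theta=\theta^j$ write $\theta\cdot P^0=\sum f_i(y)\bar g_i(\eta)$ with the least number of terms. The variables $(y,w,\eta)$ are coordinates on $\mathcal M_0$. So the hypothesis gives the identity
$$\sum (Lf_i)(y,w)\,\bar g_i(\eta)=\frac1{2i}L(\theta'\cdot w')(y,w).$$
The $\bar g_i$ vanish at $\eta_0$, so $1,\bar g_1,\bar g_2,\dots$ are linearly independent. Hence $Lf_i=0$. As $j$ varies, the $f_i$ span $\mathcal E$. Now apply Lemma 6.

3) A tangent field $L$ of type $(1,0)$ has no $Y$-component by 2). Applying it to $w=Q^0(y,\eta,\tau)$ gives $Lw=0$. This proves Lemma 8.

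\gap

\textbf{4. Two Examples in Low Dimension}

\gap

The examples in this section are not used in the proof. They show what Lemma 6 achieves and where the number two comes from.

Let $P=|z_1^2-z_2^3|^2+|z_2|^8$. For any positive weights of $z_1$ and $z_2$, the lowest part of $P$ is $|z_1|^4$, $|z_2|^6$ or $|z_1^2-z_2^3|^2$. Each of these models is holomorphically degenerate. The substitution $z_1=x^3+ex^5$, $z_2=x^2$ gives instead
$$P^0=|x|^{16}(1+4|e|^2).$$
Its essential space is spanned by the independent functions $x^8$ and $ex^8$.

Next take $\im w=|z|^2$ and the field $zw\,\partial_z+w^2\partial_w$, which vanishes to order two. Its flow sends $w$ to $w/(1-sw)$. As a polynomial in $s$, the denominator has the reciprocal root $\lambda=w$. This root is never real on the pseudoconvex side, and it vanishes to first order at the origin, as Hopf's lemma demands. For a field of order three the reciprocal roots would vanish to second order, which Hopf's lemma forbids. The field $w^3\partial_w$ on the Levi-flat surface $\im w=0$ escapes this argument because its flow is not rational.

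\gap

\textbf{5. Two-Jet Determination in the General Case}

\gap

Suppose that $H\neq\mathrm{id}$ is a formal automorphism of $(M,0)$ whose 2-jet is the identity. Then $X=\log H$ is a nonzero formal holomorphic vector field with coefficients in $\mathfrak m^3$, where $\mathfrak m$ is the maximal ideal of $\C[[z,w]]$. The logarithmic series converges $\mathfrak m$-adically, so $X+\bar X$ preserves the ideal generated by $w-Q$.

Express $X$ in the variables $(x,e,w)$. Let $X_0\neq0$ be its component of lowest weight, and let $\kappa$ be that weight. The field $X_0$ is rational on $Y\times\C^d$ and regular for $x\neq0$. The component of weight $m_k+\kappa$ of the $k$-th tangency equation shows that $X_0+\bar X_0$ is tangent to $\mathcal M_0$.

Put $\mathcal A=\mathcal O(E)[x,w]$. Let $\mathcal K$ be its fraction field, and let $\mathfrak j$ be the ideal $(x,w_1,\dots,w_d)$.

\gap

\textbf{Lemma 9.} \textit{If $f\in\mathcal E$ or $f=w_j$, then $X_0^kf\in\mathfrak j^{2k+1}$ for all $k\geq0$.}

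\textbf{Proof.} We may assume that $f$ is the initial form, of weight $\alpha$, of some $h\in\mathfrak m$. Then $X_0^kf$ is the component of weight $\alpha+k\kappa$ of $X^kh$. We have $X^kh\in\mathfrak m^{2k+1}$, and each $z_i$ is divisible by $x$. This proves Lemma 9.

\gap

Let $\mathbf f$ be the vector consisting of $w'$ and a homogeneous basis $h_1,h_2,\dots$ of $\mathcal E$. For $Z=(y,w)$ put
$$F(s,Z)=\sum_{k\geq0}\frac{s^k}{k!}X_0^k\mathbf f(Z).$$
For $x\neq0$ and small $s$ this is $\mathbf f\circ\exp(sX_0)$.

\gap

\textbf{Lemma 10.} \textit{$F$ is a rational function of $(s,Z)$.}

\textbf{Proof.} Elements of $\mathfrak j^{2k+1}$ have weight at least $2k+1$. So if $\kappa\leq0$, the series terminates by Lemma 9. Assume that $\kappa>0$.

Take $q\in M_0$ with $x\neq0$ and a small $s_0>0$, and let $\varphi=\exp(s_0X_0)$ near $q$. By Lemmas 7 and 8 and Theorem 5, applied in \'etale coordinates, $\varphi$ is algebraic. Thus $\mathcal L=\mathcal K(\mathbf f\circ\varphi)$ is a finite extension of $\mathcal K$. In particular it is closed under differentiation. We show that $\mathcal L=\mathcal K$.

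Regard $\mathcal L$, its conjugate $\bar{\mathcal L}$, and the function field $\Omega$ of $\mathcal M_0$ as fields of meromorphic germs on $\mathcal M_0$ at $(q,\bar q)$. Write $P^0=\sum p_{ij}h_i\bar h_j$, keeping only the components that correspond to $w'$. On $\mathcal M_0$ we have
$$w'\circ\varphi-\tau'\circ\bar\varphi=2i\sum p_{ij}\,(h_i\circ\varphi)(\bar h_j\circ\bar\varphi).$$
The map $\varphi$ sends a fiber of $\pi_2$ onto an open piece of a graph over $Y$. So $1$ and the $h_i\circ\varphi$ are linearly independent on such a fiber. Differentiate the identity along the fibers of $\pi_2$ and apply Cramer's rule. This shows that $\tau'\circ\bar\varphi$ and the components of $\sum_jp_{ij}\,\bar h_j\circ\bar\varphi$ belong to $\Omega\mathcal L$. By the minimality of $\mathcal E$, so does each $\bar h_j\circ\bar\varphi$. Hence $\bar{\mathcal L}\subset\Omega\mathcal L$, and by symmetry
$$\Omega\mathcal L=\Omega\bar{\mathcal L}.$$

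Let $\mathcal C$ be the normalization of $Y\times\C^d$ in $\mathcal L$. Both $\pi_1$ and $\pi_2$ are projections of products with irreducible smooth fibers. The equality of fields therefore says that the covers $\pi_1^*\mathcal C$ and $\pi_2^*\bar{\mathcal C}$ of $\mathcal M_0$ coincide. So the branch divisor of this cover is a union of leaves of both foliations.

If this divisor were nonempty, then by \eqref{normal} it would contain a point $((0,e_0,w),(\eta_0,w))$. The dilations move such a point arbitrarily close to $(q_0,\bar q_0)$. So the brackets of the two foliations span the tangent space there, and no invariant divisor passes through it.

By purity of the branch locus, $\mathcal C$ is unramified. Since $\C^d$ is simply connected, $\mathcal C$ is the pullback of a connected cover $Y'\to Y$. Restrict our cover of $\mathcal M_0$ to a fiber of $\pi_2$, which is a copy of $Y$. As $\pi_1^*\mathcal C$ it equals $Y'$, and as $\pi_2^*\bar{\mathcal C}$ it is trivial. Hence $Y'=Y$ and $\mathcal L=\mathcal K$.

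Thus $F(s_0,\cdot)$ is rational. For a component $F_i$ that comes from a function of weight $\alpha$, we have
$$F_i(t^\kappa s_0,Z)=t^{-\alpha}F_i(s_0,\delta_tZ).$$
The right side is rational in $(t,Z)$, and the left side is a power series in $t^\kappa$. So $F_i$ is rational in $(s,Z)$. This proves Lemma 10.

\gap

Let $D\in\mathcal K[s]$ be the least common denominator of the components of $F$, normalized by $D(0)=1$.

\gap

\textbf{Lemma 11.} \textit{Every factor of $D$ with constant term $1$ lies in $\mathcal A[s]$, and its coefficient of $s^k$ lies in $\mathfrak j^{2k}$. The coefficient of $s^k$ in $DF$ has components in $\mathfrak j^{2k+1}$.}

\textbf{Proof.} Let $v$ be a discrete valuation of $\mathcal K$, trivial on $\C$, such that $v(X_0^k\mathbf f)\geq bk$ for all $k$. Extend it to the algebraic closure. The series $F$ converges $v$-adically in the disc $v(s)>-b$, so it has no pole there. Hence every reciprocal root $\lambda$ of $D$ satisfies $v(\lambda)\geq b$. The coefficient of $s^k$ in a normalized factor then has value at least $bk$.

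Apply this with $b=0$ to the prime divisors of $Y\times\C^d$, and with $b=2$ to the $\mathfrak j$-adic order. The assertion about $DF$ follows from Lemma 9. This proves Lemma 11.

\gap

Fix one of the plurisubharmonic functions $\varrho=\varrho_{\theta^j}$. It has the form $R(\mathbf f,\bar{\mathbf f})$ for a real polynomial $R$. Put
$$\Psi=R(F,\bar F)\qquad\text{on }\{D\neq0\}\subset\C\times Y\times\C^d .$$

The function $R$ is plurisubharmonic on a dense Zariski open subset of the closure of the image of $\mathbf f$, namely one over which $\mathbf f$ is a surjective submersion. The map $F$ takes values in this closure. It is dominant because $F(0,\cdot)=\mathbf f$. So $\Psi$ is plurisubharmonic on a dense open set, and hence on all of $\{D\neq0\}$.

For small real $s$ the flow preserves $M_0$. Analytic continuation of $|D|^2\Psi$ along the connected manifold $\R\times M_0$ gives
\begin{equation}\label{zero}
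\Psi=0\qquad\text{on }(\R\times M_0)\setminus\{D=0\}.
\end{equation}

\gap

\textbf{Lemma 12.} \textit{$\Psi$ extends to a plurisubharmonic function on $\C\times Y\times\C^d$.}

\textbf{Proof.} We may assume that $\Psi\not\equiv0$. Let $\Delta$ be an irreducible factor of $D$ with constant term $1$, and let $S=\{\Delta=0\}$. This is an irreducible hypersurface. Let $S^0\subset S$ be the connected Zariski open set where $d\Delta\neq0$ and the other irreducible factors do not vanish.

It suffices to prove that $\Psi$ is locally bounded near $S^0$, for every $\Delta$. Indeed, $\Psi$ then extends across the sets $S^0$. What remains is an analytic set of codimension at least two, and plurisubharmonic functions extend across such sets \cite{GR}.

Near a point of $S^0$ choose coordinates $(t,\sigma)$, where $t=\Delta$ and $\sigma$ ranges over a small ball in $S^0$. Expand $\Psi=\sum_j\Psi_j(t,\sigma)$, where $\Psi_j$ is a Laurent polynomial in $(t,\bar t)$, homogeneous of degree $j$. The least $j$ with $\Psi_j\not\equiv0$ is the same along all of $S^0$. If it is nonnegative, we are done. Suppose that it equals $-k<0$. We derive a contradiction in four steps.

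\gap

a) \textit{The set $\Theta=\{\sigma:\Psi_{-k}(\cdot,\sigma)\equiv0\}$ is pluripolar.} The function $\Psi_{-k}=\lim_{\varepsilon\to0}\varepsilon^k\Psi(\varepsilon t,\sigma)$ is plurisubharmonic for $t\neq0$. So is its average $\beta(\sigma)|t|^{-k}$ over rotations of $t$. Since $|t|^{-k}$ is strictly subharmonic, $\beta\geq0$. Substituting $t=e^{-g(\sigma)/k}$ shows that $\beta e^{\re g}$ is plurisubharmonic for every holomorphic $g$. Hence $\log\beta$ is plurisubharmonic.

If $\beta\not\equiv0$, then $\Theta$ lies in the pluripolar set $\{\beta=0\}$. If $\beta\equiv0$, the nonnegative Levi form of $\Psi_{-k}$ has zero average and so vanishes. Then $\Psi_{-k}=\re(g(\sigma)t^{-k})$ with $g\not\equiv0$ holomorphic, and $\Theta=\{g=0\}$.

\gap

b) \textit{$\Delta$ has a continuous logarithm on $(\R\times B)\setminus S$.} Here $B\subset M_0$ is a small ball around $q_0$ at all points of which $M_0$ is minimal. Put $\Sigma=S\cap(\R\times B)$.

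By Lemma 11, $\Delta(s,q_0)=1$. So for each real $s$ the slice $\Sigma_s\subset B$ lies in a complex hypersurface. A real hypersurface of $B$ with this property is tangent to the complex tangent bundle of $M_0$, which minimality forbids. Thus $\Sigma_s$ has codimension at least two in $B$, and so does $\Sigma$ in $\R\times B$.

Stratify $\Sigma$, and let $\Lambda$ be a connected stratum of codimension two. Its dimension is $2n+d-1$. It cannot have CR dimension $n$ on an open subset, since by minimality it would then contain an open piece of some $\{s\}\times M_0$. So at a general point its CR dimension is at most $n-1$. Its tangent space there spans a complex space of dimension at least $n+d=\dim S$. Therefore an open piece of $\Lambda$ is a real-analytic generic submanifold of $S^0$. Such a submanifold is not pluripolar. By a), $\Lambda$ contains a point $(0,\sigma_0)\in S^0$ with $\sigma_0\notin\Theta$.

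Choose a closed arc of the unit circle on which $\Psi_{-k}(\cdot,\sigma_0)$ does not vanish. Then $\Psi\neq0$ at all points near $(0,\sigma_0)$ where $t/|t|$ lies in this arc. By \eqref{zero}, $\Delta/|\Delta|$ omits the arc on $(\R\times B)\setminus\Sigma$ near that point. So $\Delta$ has winding number zero along a meridian of $\Lambda$. These meridians generate the first homology group of $(\R\times B)\setminus\Sigma$, and b) follows.

\gap

c) \textit{$\Delta(s,Z)\neq0$ for $s\in\R$ and $Z\in W$.} Here $W$ is a connected wedge given by Theorem 4 for $B$ and the defining function $\im w-\Phi^0$.

Fix $s\in\R$ and an integer $j\geq1$. Extend $\exp(\frac1j\log\Delta(s,\cdot))$ by zero to $\Sigma_s$. The result is continuous on $B$ and CR outside $\Sigma_s$. Sets of zero Hausdorff measure in codimension one are removable for bounded solutions of first order linear equations \cite{HP}. So this function is CR on $B$ and extends holomorphically to $W$. By uniqueness, the extension is a $j$-th root of $\Delta(s,\cdot)$. A nonzero holomorphic function that has roots of all orders has no zeros.

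\gap

d) \textit{Hopf's lemma.} Write $\Delta=1+\Delta_1s+\dots+\Delta_ls^l$ with $l\geq1$ and $\Delta_l\not\equiv0$. Consider the roots of
$$\lambda^l+\Delta_1(Z)\lambda^{l-1}+\dots+\Delta_l(Z),\qquad Z\in W .$$
By c), none of them is real and nonzero.

None of them is zero either. Otherwise take a small disc in $W$, centered at a zero of $\Delta_l$, on which $\Delta_l\not\equiv0$. After a ramified change of parameter the roots become holomorphic functions on this disc, none identically zero. One of them vanishes at the center, so it takes nonzero real values nearby.

Hence the number of roots in each open half-plane is constant on $W$. Let $\lambda^*(Z)$ be the sum of the roots in a half-plane that contains at least one. It is holomorphic on $W$, and $\im\lambda^*$ has a fixed strict sign.

Take a vector $v$ in the cone of the wedge. Since $\Phi^0=0$ for $x=0$, the half-disc
$$\{(0,e_0,\omega v):\ \im\omega>0,\ |\omega|<\varepsilon\}$$
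lies in $W$. On it $\Delta_i=O(|\omega|^{2i})$ by Lemma 11, so $\lambda^*=O(|\omega|^2)$. But a positive harmonic function on a half-disc is bounded below by a positive multiple of $|\omega|$ along the imaginary axis near $0$. This contradiction proves Lemma 12.

\gap

\textbf{Lemma 13.} \textit{$X_0\varrho=0$ on a nonempty open subset of $M_0$.}

\textbf{Proof.} Let $A$ be a disc of class $C^{1,\alpha}$ attached to $M_0$ with $A(1)=q_0$. For real $a$ and $b$ put
$$s(\zeta)=a+ib\,\frac{1+\zeta}{1-\zeta},\qquad G(\zeta)=\Psi(s(\zeta),A(\zeta)).$$
By Lemma 12, $G$ is subharmonic in the unit disc. It is bounded above outside any neighborhood of $\zeta=1$.

As $\zeta\to1$ we have $s=O(|1-\zeta|^{-1})$, while the components $x$ and $w$ of $A$ are $O(|1-\zeta|)$. By Lemma 11,
$$D(s(\zeta),A(\zeta))\to1,\qquad F(s(\zeta),A(\zeta))\to0 .$$
So $G$ is bounded above on the whole disc. Moreover, $D(s(\zeta),A(\zeta))$ is a nonzero holomorphic function that is continuous on the closed disc. It is therefore nonzero almost everywhere on the circle. At these points $s$ is real, and $G$ has boundary value zero by \eqref{zero}. The maximum principle gives $G\leq0$.

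Fix $\zeta$ with $|\zeta|<1$. As $a$ and $b$ vary, $s(\zeta)$ takes every complex value. So the subharmonic function $\Psi(\cdot,A(\zeta))$ is bounded above on $\C$, and hence is constant. Its derivative $\partial/\partial s$ at $s=0$ is $(X_0\varrho)(A(\zeta))$, which must then vanish.

By Lemma 9, $X_0\varrho$ is continuous on $Y\times\C^d$. So it vanishes on the boundary of $A$. It remains to apply part 2 of Theorem 4. This proves Lemma 13.

\gap

We can now state and prove the main result.

\gap

\textbf{Theorem 14.} \textit{Let $M\subset\C^N$ be a smooth generic submanifold of arbitrary codimension. Assume that $M$ is pseudoconvex near $p$ and has finite Bloom--Graham type and finite D'Angelo type at $p$. Then a formal automorphism of $(M,p)$ whose 2-jet is the identity is itself the identity.}

\textbf{Proof.} Otherwise we obtain the field $X_0\neq0$ constructed above. Lemma 13 applies to each $\varrho_{\theta^j}$. By Lemma 8, the $Y$-component of $X_0$ is zero. By Lemma 9,
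$$X_0=\sum g_k\frac{\partial}{\partial w_k},\qquad g_k\in\mathfrak j^3 .$$
So the field $\mathcal X=X_0+\bar X_0$ on $\mathcal M_0$ is holomorphic near $(q_0,\bar q_0)$ and vanishes at that point. It preserves both foliations, and it annihilates all functions of $(y,\eta)$.

The foliations are spanned by fields $L_i$ and $\bar L_i$ that project to coordinate fields on $Y\times\bar Y$. The bracket $[\mathcal X,L_i]$ is tangent to the same foliation as $L_i$ and projects to zero. Hence it is zero, and the same holds for $[\mathcal X,\bar L_i]$. Thus $\mathcal X$ commutes with all iterated brackets of these fields. By Lemma 7 they contain a frame at $(q_0,\bar q_0)$. A field that commutes with a frame and vanishes at one point vanishes nearby. So $X_0=0$, a contradiction. This proves Theorem 14.

\gap

\textbf{Corollary 15.} \textit{Let $M$ be a real-analytic generic submanifold that is pseudoconvex near $p$, is minimal at $p$, and contains no complex curve through $p$. The last condition holds automatically if $M$ is compact. Let $H_1$ and $H_2$ be germs of biholomorphisms at $p$ that send $M$ into the same real submanifold $M'$ with $\dim M'=\dim M$. If their 2-jets at $p$ agree, then $H_1=H_2$.}

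\textbf{Proof.} A compact real-analytic subset of $\C^N$ contains no complex curve \cite{DF}. We check that $M$ has finite D'Angelo type at $p$. If not, the hypersurface $\im t=\sum\rho_j^2$ in $\C^{N+1}$ has infinite type at $(p,0)$. It then contains a complex curve through that point \cite[Ch. 4]{DA}. Along this curve $\im t\geq0$, so $t\equiv0$ and the curve lies in $M$, contrary to the hypothesis.

Now apply Theorem 14 to $H_2^{-1}\circ H_1$. This proves Corollary 15.

\gap

In the same way, two smooth CR diffeomorphisms between manifolds satisfying the hypotheses of Theorem 14 have the same Taylor series at $p$ as soon as they have the same 2-jet.

The following examples illustrate the range of the theorem and show that it is sharp.

\gap

\textbf{Example 16.} Let $P_1,\dots,P_d$ be linearly independent plurisubharmonic polynomials without pluriharmonic terms. Assume that $|P_1|+\dots+|P_d|\geq\varepsilon|z|^T$ near $0$. Then $\{\im w_j=P_j(z,\bar z)\}$ satisfies the hypotheses of Theorem 14. So does every pseudoconvex perturbation by terms of sufficiently high order. For instance, one may take
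$$\im w_1=|z_1^2-z_2^3|^2+|z_2|^8,\qquad \im w_2=|z_1z_2|^2+|z_1|^8+\tfrac{15}{7}|z_1|^2\re z_1^6 .$$
The Levi form of this manifold vanishes at the origin.

\gap

\textbf{Example 17.} The manifold $\{\im w_j=|z_j|^{2k_j},\ 1\leq j\leq d\}$ satisfies the hypotheses. For real $s$ it admits the automorphism
$$z_1\mapsto z_1(1-sw_1)^{-1/k_1},\qquad w_1\mapsto w_1(1-sw_1)^{-1},$$
whose 1-jet is the identity. So the order two cannot be lowered in any codimension.

\gap

\textbf{Example 18.} Finite Bloom--Graham type cannot be dropped: the manifold $\{\im w_1=|z|^2,\ \im w_2=0\}$ admits the maps $w_2\mapsto w_2+w_2^k$.

Finite D'Angelo type cannot be replaced by holomorphic nondegeneracy. Put $a=z_1^l$ and consider the hypersurface
$$\im w=|a|^4+|a|^2\big(\im(z_2\bar a)\big)^2$$
in $\C^3$. In the variables $(a,z_2)$, the complex Hessian of the right side has diagonal entries $4|a|^2+O(|a|^2|z_2|^2)$ and $\frac12|a|^4$. Its off-diagonal entry is $O(|a|^3|z_2|)$. So near the origin the hypersurface is pseudoconvex, and it is strongly pseudoconvex where $z_1\neq0$. It is minimal and holomorphically nondegenerate. For real $s$ it admits the maps $z_2\mapsto z_2+sz_1^l$, whose $(l-1)$-jet is the identity.

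\gap

Pseudoconvexity entered the proof only through part 1 of Lemma 8. The construction of the model and the rationality of the flow do not need it. We do not know whether the theorem itself needs it.

\gap

\textbf{Question 19.} Does Theorem 14 hold in codimension $d\geq2$ without the assumption of pseudoconvexity?

\begin{thebibliography}{99}

\bibitem{AM} M. T. Al Masri, F. Bertrand, F. Meylan, L. Oueidat, H. Zoghaib, \emph{Generalized stationary discs attached to degenerate submanifolds in $\C^N$}, arXiv:2602.19717.

\bibitem{BER96} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Algebraicity of holomorphic mappings between real algebraic sets in $\C^n$}, Acta Math. 177 (1996), 225--273.

\bibitem{BER} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.

\bibitem{Be} V. K. Beloshapka, \emph{Model CR surfaces: weighted approach}, arXiv:2112.14521.

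\bibitem{BM} F. Bertrand, F. Meylan, \emph{Nondefective lifts of stationary discs and the 2-jet determination problem}, arXiv:2611.26498.

\bibitem{BG} T. Bloom, I. Graham, \emph{On ``type'' conditions for generic real submanifolds of $\C^n$}, Invent. Math. 40 (1977), 217--243.

\bibitem{BK} D. M. Burns, S. G. Krantz, \emph{Rigidity of holomorphic mappings and a new Schwarz lemma at the boundary}, J. Amer. Math. Soc. 7 (1994), 661--676.

\bibitem{Ca} D. Catlin, \emph{Boundary invariants of pseudoconvex domains}, Ann. of Math. 120 (1984), 529--586.

\bibitem{CM} S. S. Chern, J. K. Moser, \emph{Real hypersurfaces in complex manifolds}, Acta Math. 133 (1974), 219--271.

\bibitem{DA} J. P. D'Angelo, \emph{Several complex variables and the geometry of real hypersurfaces}, CRC Press, 1993.

\bibitem{DF} K. Diederich, J. E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978), 371--384.

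\bibitem{Du} T. W. Dub\'e, \emph{The structure of polynomial ideals and Gr\"obner bases}, SIAM J. Comput. 19 (1990), 750--773.

\bibitem{ELZ} P. Ebenfelt, B. Lamel, D. Zaitsev, \emph{Finite jet determination of local analytic CR automorphisms and their parametrization by 2-jets in the finite type case}, Geom. Funct. Anal. 13 (2003), 546--573.

\bibitem{GR} H. Grauert, R. Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956), 175--194.

\bibitem{GM} J. Gregorovi\v{c}, F. Meylan, \emph{Construction of counterexamples to the 2-jet determination Chern--Moser theorem in higher codimension}, arXiv:2010.10220.

\bibitem{HP} R. Harvey, J. Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970), 39--56.

\bibitem{KK} S.-Y. Kim, M. Kol\'a\v{r}, \emph{Infinitesimal symmetries of weakly pseudoconvex manifolds}, arXiv:1905.06456.

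\bibitem{KM} M. Kol\'a\v{r}, F. Meylan, \emph{Higher order symmetries of real hypersurfaces in $\C^3$}, arXiv:1508.02260.

\bibitem{KMZ} M. Kol\'a\v{r}, F. Meylan, D. Zaitsev, \emph{Chern--Moser operators and polynomial models in CR geometry}, Adv. Math. 263 (2014), 321--356.

\bibitem{KoMo} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LM07} B. Lamel, N. Mir, \emph{Finite jet determination of CR mappings}, Adv. Math. 216 (2007), 153--177.

\bibitem{LM22} B. Lamel, N. Mir, \emph{Two decades of finite jet determination of CR mappings}, Complex Anal. Synerg. 8 (2022), article 19.

\bibitem{MS} D. Maclagan, B. Sturmfels, \emph{Introduction to tropical geometry}, Amer. Math. Soc., 2015.

\bibitem{T88a} A. Tumanov, \emph{Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. 136 (1988), 128--139.

\bibitem{T88b} A. Tumanov, \emph{Finite-dimensionality of the group of CR automorphisms of a standard CR manifold, and proper holomorphic mappings of Siegel domains}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 651--659.

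\bibitem{T20} A. Tumanov, \emph{Stationary discs and finite jet determination for CR mappings in higher codimension}, arXiv:1912.03782.

\bibitem{We} S. M. Webster, \emph{On the mapping problem for algebraic real hypersurfaces}, Invent. Math. 43 (1977), 53--68.

\end{thebibliography}

\end{document}
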